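# Approximating Arrow-Debreu Equilibria within a Doubly Logarithmic Factor

Claude

*Autonomous unpublished manuscript*

**Abstract**

We give a deterministic polynomial-time approximation algorithm for Arrow-Debreu exchange markets with arbitrary monotone concave utilities. It finds prices and a market-clearing allocation under which every trader gets at least a $1/\alpha$ fraction of the best utility she can afford, where $\alpha=(1+o(1))\ln\ln m$ and $m$ is the number of goods. For CES markets with parameter $\rho<-1$, whose equilibrium problem is PPAD-complete, the factor is $O(1+\log|\rho|)$, independent of the size of the market. For CES markets with $\rho<0$ and for Leontief markets, the guarantee also holds with exactly optimal bundles: no good is demanded at more than $\alpha$ times its supply.

## 1 Introduction

The theorem of Arrow and Debreu [AD54] promises, under mild conditions, prices at which the independent choices of all traders fit the available supply. How much of this promise can be kept in polynomial time is a basic question of algorithmic economics.

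In an exchange market, each trader $i$ brings an endowment $\mathbf w_i$ of $m$ divisible goods and has a utility function $u_i$. At prices $\mathbf p$ her income is $\mathbf p\cdot\mathbf w_i$. An equilibrium is a price vector, together with a division of the goods, under which every trader holds a best bundle among those she can afford.

Efficient algorithms are known under weak gross substitutability [CMV05, BGH19, GHV23], and for CES utilities with $-1\le\rho<0$ [CMPV05]. Outside these classes the known results are largely negative. The problem is PPAD-hard for Leontief utilities [CSVY06] and for separable piecewise-linear concave utilities [CDDT09]. Chen, Paparas and Yannakakis [CPY17] proved hardness for CES utilities with any fixed $\rho<-1$, and for every non-monotone family combined with linear utilities. Rubinstein [Rub18] extended the latter result to a small constant error.

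These results concern approximation factors close to $1$. They leave open the question that normally follows a hardness theorem:

> *How well can an equilibrium of a general exchange market be approximated in polynomial time?*

**Markets with Concave Utilities**

Call prices and an allocation an *$\alpha$-equilibrium* if the market clears, all budgets are respected, and every trader gets at least $1/\alpha$ of the best utility she can afford. This relaxation is standard; see [GTV25, DFHM26] and the references there.

For Fisher markets, where budgets are fixed in advance, Garg, Tao and Végh [GTV25] showed that maximizing Nash welfare gives a $2$-equilibrium for all concave utilities. Deligkas, Fearnley, Hollender and Melissourgos [DFHM26] showed that some constant factor $\alpha>1$ is PPAD-hard, in Fisher and exchange markets alike. They assume the PCP-for-PPAD conjecture, a proof of which has since been announced [Ope26].

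Exchange markets have a further difficulty, because incomes depend on the prices being sought. This feedback alone makes Leontief and CES markets hard, as their Fisher versions are convex programs [Eis61]. A factor of $m$ is trivial (Section 2.1). We know of no published polynomial-time algorithm with a factor $m^{o(1)}$, even for Leontief utilities.

**Theorem 1** (Informal)**.** *In every exchange market with monotone concave utilities, an $\alpha$-equilibrium with $\alpha=(1+o(1))\ln\ln m$ can be computed in polynomial time. If each trader is interested in at most $d$ goods, then $m$ can be replaced by $d$.*

We assume no separability, homogeneity, substitutability or connectivity. The constants are moderate: $\alpha\le 16$ for every market with at most $2^{64}$ goods.

**Markets with CES Utilities**

The same algorithm does better when goods can be substituted for one another, however weakly. Here we can also keep bundles exactly optimal and relax market clearing instead, as in [CPY17].

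**Theorem 2** (Informal)**.** *In a CES market with parameter $\rho<-1$, one can compute in polynomial time prices at which the demand for every good is at most $O(1+\log|\rho|)$ times its supply. In a Leontief market the same holds with factor $(1+o(1))\ln\ln m$.*

So each of the CES problems shown to be PPAD-complete in [CPY17] has a constant-factor approximation. We do not obtain a single constant for all markets, and we do not prove that the growth in $m$ is necessary.

**Related Techniques**

Our algorithm raises prices by solving a sequence of Fisher markets. Alternating between Fisher markets and income updates goes back to Jain, Mahdian and Saberi [JMS03]. Ascending prices are used in [GK04, BGH19, GHV23]. All of these rely on gross substitutability.

Our Fisher step is the Eisenberg-Gale program [EG59] with reserve prices, in which each trader gets her *Gale demand* [NS18]. Our conversion of Gale demands into approximately optimal bundles is the argument of [GTV25]. The Eisenberg-Gale dual has been used as a potential for price adjustment in [CCD20].

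Between Fisher steps we apply a multiplicative update with an additive $1/d$ term, taken from online covering and packing [BN09, GN14]. The new ingredient is an inequality (Lemma 4) that bounds the total rise in prices by the *logarithm* of the loss suffered by such an online scheme. That loss is $O(\log d)$, which gives the double logarithm.

Section 2 gives definitions, formal statements and a proof sketch. Section 3 presents the algorithm and proves it correct, using a bound established in Section 4. Section 5 treats exact demands in CES and Leontief markets. Section 6 implements the Fisher step, and Section 7 concludes.

## 2 Preliminaries and Main Results

**Notation.** We write $[n]=\{1,\dots,n\}$, $\mathbf 1$ for the all-ones vector, and $\|\cdot\|$ for the $\ell_1$ norm. Inequalities between vectors and powers of vectors are taken coordinatewise.

### 2.1 Markets and Approximate Equilibria

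A market has $n$ traders and $m$ goods. Trader $i$ has a nonzero endowment $\mathbf w_i\in\mathbb Q_+^m$, and units are chosen so that $\sum_i\mathbf w_i=\mathbf 1$. Her utility $u_i:\mathbb R_+^m\to\mathbb R_+$ is continuous, concave and nondecreasing, and is scaled so that $u_i(\mathbf 1)=1$. We often use the following consequence of concavity and $u_i(\mathbf 0)\ge 0$:

$$u_i(\lambda\mathbf x)\ge\lambda\,u_i(\mathbf x),\qquad\text{for all }\lambda\in[0,1].\tag{1}$$

Each trader also specifies a nonempty set $S_i\subseteq[m]$ such that $u_i$ depends only on the goods in $S_i$. The choice $S_i=[m]$ is always allowed.

Utilities are given by value oracles, which return $u_i(\mathbf x)$ to a requested number of bits. Polynomial time counts both oracle calls and bit operations. The usual explicit families, such as piecewise-linear and CES utilities, have polynomial-time oracles.

For $\mathbf p>\mathbf 0$ and $b>0$, let

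$$v_i(\mathbf p,b)=\max\{u_i(\mathbf y):\mathbf y\ge\mathbf 0,\ \mathbf p\cdot\mathbf y\le b\}>0.$$

**Definition 1** ($\alpha$-Equilibria)**.** *Prices $\mathbf p>\mathbf 0$ and bundles $\mathbf x_1,\dots,\mathbf x_n\ge\mathbf 0$ form an $\alpha$-equilibrium if $\sum_i\mathbf x_i=\mathbf 1$ and, for every $i$,*

$$\mathbf p\cdot\mathbf x_i=\mathbf p\cdot\mathbf w_i\qquad\text{and}\qquad \alpha\cdot u_i(\mathbf x_i)\ge v_i(\mathbf p,\mathbf p\cdot\mathbf w_i).$$

For example, $\mathbf p=\mathbf 1$ and $\mathbf x_i=(\|\mathbf w_i\|/m)\mathbf 1$ form an $m$-equilibrium, by (1).

Definition 1 lets a trader spend part of her income on goods that are useless to her. The next notion, from [CPY17], relaxes clearing instead.

**Definition 2** ($\epsilon$-Approximate Market Equilibria)**.** *A price vector is an $\epsilon$-approximate market equilibrium if the traders can be assigned optimal bundles whose sum is at most $(1+\epsilon)\mathbf 1$.*

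### 2.2 Narrow and Elastic Traders

When $u_i$ is homogeneous of degree one, let $e_i(\mathbf p)=\min\{\mathbf p\cdot\mathbf y:u_i(\mathbf y)\ge1\}$ be her unit cost. Then

$$v_i(\mathbf p,b)=b/e_i(\mathbf p)\qquad\text{and}\qquad e_i(\mathbf p)\,u_i(\mathbf x)\le\mathbf p\cdot\mathbf x\ \text{ for all }\mathbf x\ge\mathbf 0.\tag{2}$$

**Definition 3.** *Let $L\ge3$ be an integer and $\theta=1-1/L$.*

1. *Trader $i$ is $L$-narrow if $|S_i|\le2^L$.*
2. *She is $L$-elastic if $u_i$ is homogeneous of degree one and $\mathbf z\mapsto e_i(\mathbf z^{1/\theta})^\theta$ is concave on the positive orthant.*

*A market has index $L$ if every trader is $L$-narrow or $L$-elastic.*

Every market has index $\max\{3,\lceil\log_2m\rceil\}$.

**Example 2.1** (CES Utilities)**.** The utility $(\sum_ja_jx_j^\rho)^{1/\rho}$ has elasticity of substitution $\sigma=1/(1-\rho)$ and unit cost

$$e(\mathbf p)=\Big(\sum_j a_j^\sigma\,p_j^{1-\sigma}\Big)^{1/(1-\sigma)}.\tag{3}$$

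Thus $e(\mathbf z^{1/\theta})^\theta$ is a multiple of a weighted power mean of $\mathbf z$ with exponent $(1-\sigma)/\theta$. This mean is concave and nondecreasing when the exponent is at most $1$. So a CES trader is $L$-elastic whenever $1-\rho\le L$.

Compositions of such means are concave. Hence a nested CES trader is $L$-elastic if all of her nests have elasticity at least $1/L$. The unit cost of a Leontief trader is linear in $\mathbf p$, which is the case $\sigma=0$ of the form (3).

### 2.3 Main Results

Let $C=C(L)$ be the least positive integer such that

$$C\ \ge\ 5+\frac{L}{L-1}\ln(7LC).\tag{4}$$

Then $C\ge9$ and $C(L)=\ln L+\ln\ln L+O(1)$. Also $C(64)=14$.

**Theorem 3.** *There is a deterministic polynomial-time algorithm that, given $L$ and a market of index $L$, computes a $(C(L)+2)$-equilibrium.*

Theorem 1 is the case $L=\max\{3,\lceil\log_2d\rceil\}$.

**Theorem 4.** *Suppose in addition that every utility is Leontief, or CES with a negative parameter. Then the prices computed in Theorem 3 form a $(C(L)+1)$-approximate market equilibrium. That is, the exact demand for every good is at most $C(L)+2$ times its supply.*

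Theorem 2 follows by taking $L=\lceil1-\rho\rceil$ for CES markets and $L=\max\{3,\lceil\log_2m\rceil\}$ for Leontief markets. We also obtain an approximation of the core.

**Corollary 1.** *Let $\mathbf x$ be the allocation of Theorem 3 and $\alpha=C(L)+2$. No nonempty coalition can divide its own endowment so that every member $i$ gets utility more than $\alpha\,u_i(\mathbf x_i)$.*

*Proof.* Each member's bundle would cost more than her income. Together the bundles would cost more than the coalition's endowment. □

### 2.4 Proof Sketch

We start from unit prices and only raise them. In each round, every trader gets a budget equal to a $1/C$ fraction of her income. We solve a Fisher market with these budgets, using the current prices as reserve prices. If no price moves much, we are done.

Otherwise incomes have grown, and we must repeat. The danger is that prices and incomes push each other up forever.

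A potential argument shows that this requires *inflation*. Suppose a unit of budget is created in round $t$, and the utility it buys then is $K$ times more than it buys at the final prices. Over the whole run, this unit accounts for at most $1+\ln K$ of the price increases made by the Fisher steps. New budget is only a $1/C$ fraction of the growth in prices. So the process dies out once $C$ exceeds the average of $\ln K$ by a constant.

To control $K$, a trader whose budget grows *bids* the increase on the goods she is buying, which raises their reserve prices at once. A good that is cheap now and expensive later can be exploited by only a few successive generations of buyers, because each generation multiplies its price. This keeps a suitable average of $K$ at $O(LC)$. Hence the average of $\ln K$ is about $\ln(LC)$, which explains (4).

## 3 The Ascending Algorithm

Fix a market of index $L$, and let

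$$C=C(L),\qquad\theta=1-1/L,\qquad\eta=(10mC)^{-4}.$$

### 3.1 Fisher Markets with Reserve Prices

Given budgets $\mathbf b>\mathbf 0$ and reserve prices $\mathbf r\ge\mathbf 1$, consider the convex program

$$\max\ \sum_ib_i\ln u_i(\mathbf x_i)-\mathbf r\cdot\mathbf X\qquad\text{subject to}\qquad\mathbf X=\sum_i\mathbf x_i\le\mathbf 1,\quad\mathbf x_i\ge\mathbf 0.\tag{5}$$

We use approximate versions of its optimality conditions.

**Definition 4.** *A solution for $(\mathbf b,\mathbf r)$ consists of prices $\mathbf p\ge\mathbf r$ and bundles $\mathbf x_i\ge\mathbf 0$, with $\mathbf x_i$ supported on $S_i$ and $u_i(\mathbf x_i)>0$, such that:*

- **(S1)** *$\mathbf X=\sum_i\mathbf x_i\le\mathbf 1$, and $\mathbf p\cdot\mathbf x_i\le b_i$ for all $i$.*
- **(S2)** *$b_i\ln u_i(\mathbf y)-\mathbf p\cdot\mathbf y\le b_i\ln u_i(\mathbf x_i)-\mathbf p\cdot\mathbf x_i+\eta b_i$ for all $i$ and all $\mathbf y\ge\mathbf 0$.*
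- **(S3)** *$(\mathbf p-\mathbf r)\cdot(\mathbf 1-\mathbf X)\le\eta\|\mathbf b\|$.*

**Lemma 1.** *Given rational $\mathbf b$ and $\mathbf r$, a rational solution can be computed in polynomial time.*

The proof is routine convex optimization and appears in Section 6.

### 3.2 Our Algorithm

Set $\mathbf r^1=\mathbf 1$ and $\mathbf b^0=\mathbf 0$. Round $t=1,2,\dots$ has four steps.

1. **Budgets.** Let $b_i^t=\mathbf r^t\cdot\mathbf w_i/C$ and $\Delta_i^t=b_i^t-b_i^{t-1}$.
2. **Fisher step.** Compute a solution $(\mathbf p^t,\mathbf x^t)$ for $(\mathbf b^t,\mathbf r^t)$. Write $s_{ij}^t=p_j^tx_{ij}^t/b_i^t$.
3. **Test.** If $\mathbf p^t\le\big(1+\frac1{2C}\big)\mathbf r^t$, stop.
4. **Bids.** For each good $j$, obtain $r_j^{t+1}$ by rounding the following number up to a multiple of $\eta$:

$$p_j^t+\sum_i\Delta_i^t\,s_{ij}^t+\sum_{i:\,j\in S_i}\frac{\Delta_i^t}{|S_i|}.$$

Prices never decrease, that is, $\mathbf 1\le\mathbf r^t\le\mathbf p^t\le\mathbf r^{t+1}$. Therefore

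$$0\le\Delta_i^t\le b_i^t,\qquad\sum_{t\le T}\Delta_i^t=b_i^T,\qquad\|\mathbf b^t\|=\|\mathbf r^t\|/C\le\|\mathbf p^t\|/C.$$

By (S1) we have $\sum_js_{ij}^t\le1$. Using also (S3), the two kinds of price increase satisfy

$$\|\mathbf p^t-\mathbf r^t\|\le2\|\mathbf b^t\|\qquad\text{and}\qquad\|\mathbf r^{t+1}-\mathbf p^t\|\le2\sum_i\Delta_i^t+m\eta.\tag{6}$$

### 3.3 Proof of Correctness

The key lemma says that prices stay bounded.

**Lemma 2.** *In every round $T$ that the algorithm reaches, $\|\mathbf p^T\|\le2mC$ and $T\le 4mC^2$.*

We first use it to prove Theorem 3.

*Proof of Theorem 3.* By Lemma 2 the algorithm stops after polynomially many rounds. Reserve prices are multiples of $\eta$ and are at most $2mC$, so every call to Lemma 1 has polynomial size.

Let $\mathbf p,\mathbf x,\mathbf b$ denote the values in the last round. The test gives

$$Cb_i\le\mathbf p\cdot\mathbf w_i\le(C+1/2)\,b_i.\tag{7}$$

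Let $\mathbf y$ be any bundle with $\mathbf p\cdot\mathbf y\le\mathbf p\cdot\mathbf w_i$, and put $U=u_i(\mathbf y)/u_i(\mathbf x_i)$. Let $\lambda=1/(4(C+1)^2)$, so that $\eta\le\lambda/4$. Apply (S2) to the bundle $(1-\lambda)\mathbf x_i+\lambda\mathbf y$. By concavity and (7),

$$\ln\big(1+\lambda(U-1)\big)\le\lambda(C+1/2)+\eta\le\lambda(C+3/4).$$

Since $e^z\le1+z+z^2$ on $[0,1]$, we get

$$U-1\le C+3/4+\lambda(C+1)^2=C+1.$$

Thus $(C+2)\,u_i(\mathbf x_i)\ge v_i(\mathbf p,\mathbf p\cdot\mathbf w_i)$.

It remains to clear the market. The unspent incomes $\delta_i=\mathbf p\cdot\mathbf w_i-\mathbf p\cdot\mathbf x_i$ are positive by (S1) and (7). They sum to $\mathbf p\cdot(\mathbf 1-\mathbf X)$, the value of the unsold goods. Give trader $i$ the fraction $\delta_i/\sum_k\delta_k$ of the unsold bundle $\mathbf 1-\mathbf X$. Now all goods are sold, all incomes are spent, and no utility has decreased. □

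To prove Lemma 2, fix a round $T$ that the algorithm reaches, and write

$$P=\|\mathbf p^T\|\qquad\text{and}\qquad B=\|\mathbf b^T\|=\sum_i\sum_{t\le T}\Delta_i^t\le P/C.$$

For $t\le T$, define the *inflation* of trader $i$ between rounds $t$ and $T$ as

$$K_i^t=\max\left\{1,\ \frac{u_i(\mathbf x_i^t)}{v_i(\mathbf p^T,b_i^t)}\right\}.$$

Sums over $(i,t)$ below range over all traders and all $t\le T$, unless stated otherwise. We need two lemmas. The first is proved in Section 4.

**Lemma 3** (Inflation Is Small)**.** *If $P\le4mC$, then $\ \sum_{i,t}\Delta_i^t\,(K_i^t)^\theta\le7LP$.*

**Lemma 4** (Rising Prices Require Inflation)**.** *We have*

$$\sum_{t\le T}\|\mathbf p^t-\mathbf r^t\|\ \le\ (1+2T\eta)B+\sum_{i,t}\Delta_i^t\ln K_i^t.$$

*Proof.* Consider the potential

$$V^t=\sum_ib_i^t\ln u_i(\mathbf x_i^t)-\mathbf p^t\cdot\mathbf X^t,$$

and set $V^0=0$ and $\mathbf p^0=\mathbf 0$. We bound $V^T$ from both sides.

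For the upper bound, apply (S2) of round $t-1$ to the bundles $\mathbf x_i^t$ and sum over $i$:

$$\sum_ib_i^{t-1}\ln u_i(\mathbf x_i^t)-\mathbf p^{t-1}\cdot\mathbf X^t\le V^{t-1}+\eta B.$$

For $t=1$ this holds trivially, without the error term. Since $\mathbf p^{t-1}\le\mathbf r^t$, condition (S3) gives

$$(\mathbf p^t-\mathbf p^{t-1})\cdot\mathbf X^t\ge(\mathbf p^t-\mathbf r^t)\cdot\mathbf X^t\ge\|\mathbf p^t-\mathbf r^t\|-\eta B.$$

Together these imply

$$V^t-V^{t-1}\le\sum_i\Delta_i^t\ln u_i(\mathbf x_i^t)-\|\mathbf p^t-\mathbf r^t\|+2\eta B,$$

with $\eta B$ in place of $2\eta B$ when $t=1$. Summing over $t$,

$$V^T\le\sum_{i,t}\Delta_i^t\ln u_i(\mathbf x_i^t)-\sum_{t\le T}\|\mathbf p^t-\mathbf r^t\|+(2T-1)\eta B.\tag{8}$$

For the lower bound, let $\mathbf y_i^t$ attain $v_i(\mathbf p^T,b_i^t)$, so that $u_i(\mathbf y_i^t)\ge u_i(\mathbf x_i^t)/K_i^t$. Form the convex combination

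$$\bar{\mathbf y}_i=\sum_{t\le T}\frac{\Delta_i^t}{b_i^T}\,\mathbf y_i^t.$$

Each $\mathbf y_i^t$ costs at most $b_i^t\le b_i^T$ at prices $\mathbf p^T$, so $\mathbf p^T\cdot\bar{\mathbf y}_i\le b_i^T$. Apply (S2) of round $T$ to $\bar{\mathbf y}_i$ and use the concavity of $\ln u_i$:

$$V^T\ge\sum_i\big(b_i^T\ln u_i(\bar{\mathbf y}_i)-b_i^T\big)-\eta B\ge\sum_{i,t}\Delta_i^t\big(\ln u_i(\mathbf x_i^t)-\ln K_i^t\big)-(1+\eta)B.\tag{9}$$

Comparing (8) and (9) proves the lemma. □

*Proof of Lemma 2.* We use induction on $T$. Assume the lemma for all earlier rounds.

First we bound $T$. Each of the first $T-1$ rounds failed the test, so it multiplied some price by more than $1+1/(2C)$. For $T>1$, the AM-GM inequality and the induction hypothesis give

$$\Big(1+\frac1{2C}\Big)^{T-1}\le\prod_jp_j^{T-1}\le(2C)^m.$$

Hence $T\le1+m(2C+1)\ln(2C)\le4mC^2$. In particular $T\eta\le1/2$.

Next we get a crude bound on $P$. By (6) and the induction hypothesis, $\|\mathbf r^T\|\le2mC+5m\le3mC$. This also holds for $T=1$. By (6) again, $P\le(1+2/C)\|\mathbf r^T\|\le4mC$. So Lemma 3 applies.

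The weights $\Delta_i^t/B$ sum to $1$. By Jensen's inequality and Lemma 3,

$$\sum_{i,t}\Delta_i^t\ln K_i^t\le\frac B\theta\ln\frac{7LP}{B}\le\frac{P}{C}\cdot\frac{\ln(7LC)}{\theta}.\tag{10}$$

The last step uses $B\le P/C$ and the fact that $z\ln(7LP/z)$ is increasing for $0<z\le P$.

Finally, $P$ is the initial total $m$ plus all increases made by Fisher steps and by bids. Using (6), Lemma 4 and $T\eta\le1/2$,

$$P\le m+\sum_{t\le T}\|\mathbf p^t-\mathbf r^t\|+2B+Tm\eta\le2m+4B+\sum_{i,t}\Delta_i^t\ln K_i^t.$$

By (10) and the choice (4) of $C$,

$$P\le2m+\frac PC\Big(4+\frac{\ln(7LC)}\theta\Big)\le2m+\frac{C-1}{C}\,P.$$

Therefore $P\le2mC$. □

## 4 Bounding the Inflation

We prove Lemma 3 in this section. For each good $j$ and round $t$, let

$$\ell_j^t=\sum_i\frac{\Delta_i^t}{b_i^t}\,x_{ij}^t.$$

This is the amount of good $j$ bought with new budget in round $t$. Since $\Delta_i^t\le b_i^t$ and $\mathbf X^t\le\mathbf 1$, we have $0\le\ell_j^t\le1$.

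The first sum in the bidding step equals $p_j^t\ell_j^t$. As $1+z\ge2^z$ on $[0,1]$,

$$p_j^{t+1}\ge p_j^t\cdot2^{\ell_j^t},\qquad\text{for all }t<T.\tag{11}$$

Let $N$ be the set of $L$-narrow traders. Let $E$ be the set of remaining traders, who are all $L$-elastic.

### 4.1 Narrow Traders

For $i\in N$, let $a_{ij}^t=p_j^Tx_{ij}^t/b_i^t$. Dividing $\mathbf x_i^t$ by $1+\sum_ja_{ij}^t$ gives a bundle that costs at most $b_i^t$ at prices $\mathbf p^T$. So by (1),

$$K_i^t\le1+\sum_ja_{ij}^t.\tag{12}$$

**Lemma 5.** *For every good $j$ and every $A\ge1$,*

$$\sum_{i\in N,\ t\le T:\ a_{ij}^t\le A}\Delta_i^t\,a_{ij}^t\ \le\ p_j^T\,(3+L+\log_2A).$$

*Proof.* A single round $t$ contributes at most $p_j^T\ell_j^t\le p_j^T$ to the sum. Let $\tau\le T$ be the first round in which $p_j^\tau\ge p_j^T/(2^LA)$. We split the rounds into three groups.

1. Consider the rounds $\tau\le t<T$. By (11), their values $\ell_j^t$ sum to at most $\log_2(p_j^T/p_j^\tau)\le L+\log_2A$. So these rounds contribute at most $p_j^T(L+\log_2A)$.

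2. Round $T$, and round $\tau-1$ if it exists, contribute at most $p_j^T$ each.

3. Consider the rounds $t\le\tau-2$, if there are any. Only traders with $j\in S_i$ contribute. In round $t$, each of them added at least $\Delta_i^t/2^L$ to the reserve price of $j$, through the second sum in the bidding step. All of these additions are included in $p_j^{\tau-1}$. Hence
$$\sum_{t\le\tau-2}\ \sum_{i\in N:\,j\in S_i}\Delta_i^t\le2^Lp_j^{\tau-1}<p_j^T/A.$$
As only terms with $a_{ij}^t\le A$ are counted, these rounds contribute at most $p_j^T$.

Adding the three bounds proves the lemma. □

**Lemma 6.** *We have*

$$\sum_{i\in N,\,t\le T}\Delta_i^t(K_i^t)^\theta\le\sum_{i\in N}b_i^T+P\Big(3+L+\frac L{\ln2}\Big).$$

*Proof.* Let $\psi(a)=\min\{a,a^\theta\}$. In (12), group the leading $1$ with the terms that are at most $1$. The function $z^\theta$ is subadditive, and $z^\theta\le z$ for $z\ge1$. Thus

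$$(K_i^t)^\theta\le1+\sum_j\psi(a_{ij}^t).$$

Let $\nu$ be the probability measure on $[1,\infty)$ with $\nu([A,\infty))=A^{-1/L}$. Then

$$\psi(a)=\int a\cdot\mathbb 1[a\le A]\,d\nu(A)\qquad\text{and}\qquad\int\log_2A\,d\nu(A)=\frac L{\ln2}.$$

Integrating Lemma 5 against $\nu$ gives

$$\sum_{i\in N,\,t\le T}\Delta_i^t\,\psi(a_{ij}^t)\le p_j^T\Big(3+L+\frac L{\ln2}\Big).$$

Summing over $j$ proves the lemma. □

### 4.2 Elastic Traders

We first record that a Fisher step gives a homogeneous trader a nearly optimal bundle for her budget.

**Lemma 7.** *Let $(\mathbf p,\mathbf x)$ be a solution for $(\mathbf b,\mathbf r)$, and let $u_i$ be homogeneous of degree one. Then*

$$1-2\sqrt\eta\le e_i(\mathbf p)\,u_i(\mathbf x_i)/b_i\le1.$$

*Proof.* Let $z=e_i(\mathbf p)u_i(\mathbf x_i)/b_i$ and $s=\mathbf p\cdot\mathbf x_i/b_i$. By (2) and (S1), $z\le s\le1$.

Apply (S2) to a bundle of cost $b_i$ and utility $b_i/e_i(\mathbf p)$. This gives $\ln z\ge s-1-\eta\ge z-1-\eta$. Since $z-1-\ln z\ge(1-z)^2/2$ on $(0,1]$, we get $1-z\le\sqrt{2\eta}$. □

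**Lemma 8.** *If $P\le4mC$, then for every $i\in E$ and $t\le T$,*

$$(K_i^t)^\theta\le3+\sum_js_{ij}^t\,(p_j^T/p_j^t)^\theta.$$

*Proof.* Drop the indices $i$ and $t$, so that $\mathbf p=\mathbf p^t$. Put $H=4mC$ and $k_j=(p_j^T/p_j)^\theta-1$. Since $1\le p_j\le p_j^T\le H$, we have $0\le k_j\le H$. For $\mu\in[0,1]$, define

$$q_j(\mu)=p_j(1+\mu k_j)^{1/\theta}\qquad\text{and}\qquad g(\mu)=\big(e(\mathbf q(\mu))\,u(\mathbf x)/b\big)^\theta.$$

The vector $\mathbf q(\mu)^\theta$ is affine in $\mu$, so $g$ is concave by Definition 3. As $\mathbf q(1)=\mathbf p^T$, equation (2) gives $K^\theta=\max\{1,g(1)\}$. Lemma 7 gives $1-2\sqrt\eta\le g(0)\le1$.

Since $1\le1/\theta\le2$, we have $(1+z)^{1/\theta}\le1+z/\theta+z^2$ for $z\ge0$. Combining this with $\sum_js_j\le1$,

$$\frac{\mathbf q(\mu)\cdot\mathbf x}{b}=\sum_js_j(1+\mu k_j)^{1/\theta}\le1+\frac\mu\theta\sum_js_jk_j+\mu^2H^2.$$

Now use (2) and $(1+z)^\theta\le1+\theta z$ to get

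$$g(\mu)\le1+\mu\sum_js_jk_j+\mu^2H^2.$$

Take $\mu=1/H^2$. By concavity,

$$g(1)\le g(0)+\frac{g(\mu)-g(0)}\mu\le2+\sum_js_jk_j+2\sqrt\eta\,H^2.$$

The last term is less than $1$ by our choice of $\eta$, and the lemma follows. □

**Lemma 9.** *If $P\le4mC$, then*

$$\sum_{i\in E,\,t\le T}\Delta_i^t(K_i^t)^\theta\le3\sum_{i\in E}b_i^T+P\Big(1+\frac L{\ln2}\Big).$$

*Proof.* Fix a good $j$. For $t<T$, inequality (11) and $2^z-1\ge z\ln2$ give

$$(p_j^{t+1})^{1/L}-(p_j^t)^{1/L}\ge(p_j^t)^{1/L}\cdot\frac{\ell_j^t\ln2}{L}.$$

Sum this over $t<T$, and use $\ell_j^T\le1$ for the last round:

$$\sum_{t\le T}\ell_j^t\,(p_j^t)^{1/L}\le(p_j^T)^{1/L}\Big(1+\frac L{\ln2}\Big).$$

Since $\sum_i\Delta_i^ts_{ij}^t=p_j^t\ell_j^t$ and $\theta+1/L=1$,

$$\sum_{i,t}\Delta_i^t\,s_{ij}^t\,(p_j^T/p_j^t)^\theta=(p_j^T)^\theta\sum_{t\le T}\ell_j^t\,(p_j^t)^{1/L}\le p_j^T\Big(1+\frac L{\ln2}\Big).$$

Sum over $j$ and apply Lemma 8. □

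*Proof of Lemma 3.* Add Lemmas 6 and 9. Using $B\le P$ and $L\ge3$,

$$\sum_{i,t}\Delta_i^t(K_i^t)^\theta\le3B+P\Big(4+L+\frac{2L}{\ln2}\Big)\le(7+3.9L)P\le7LP.\qquad\square$$

## 5 Exact Demands in CES and Leontief Markets

We prove Theorem 4 in this section. Let $\mathbf p,\mathbf x,\mathbf b$ and $s_{ij}$ be the values in the last round of the algorithm.

Each trader has a unit cost of the form $e_i(\mathbf p)=(\sum_jc_{ij}p_j^{1-\sigma_i})^{1/(1-\sigma_i)}$, with $c_{ij}\ge0$ and $0\le\sigma_i<1$. Her optimal bundle spends on good $j$ the fraction

$$s_{ij}^*=\frac{c_{ij}\,p_j^{1-\sigma_i}}{\sum_kc_{ik}\,p_k^{1-\sigma_i}}$$

of her income. We show that $s_{ij}^*$ is not much larger than $s_{ij}$.

Fix $i$ and $j$, and obtain $\mathbf p'$ from $\mathbf p$ by multiplying $p_j$ by $1+1/C$. By the weighted AM-GM inequality,

$$\frac{e_i(\mathbf p')}{e_i(\mathbf p)}=\Big(1-s_{ij}^*+s_{ij}^*(1+1/C)^{1-\sigma_i}\Big)^{1/(1-\sigma_i)}\ge(1+1/C)^{s_{ij}^*}.$$

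In the other direction, (2), (S1) and Lemma 7 give

$$\frac{e_i(\mathbf p')}{e_i(\mathbf p)}\le\frac{\mathbf p'\cdot\mathbf x_i}{e_i(\mathbf p)\,u_i(\mathbf x_i)}\le\frac{1+s_{ij}/C}{1-2\sqrt\eta}.$$

Take logarithms, using $\ln(1+1/C)\ge1/(C+1)$ and $-\ln(1-2\sqrt\eta)\le4\sqrt\eta$. We get

$$s_{ij}^*\le(1+1/C)\big(s_{ij}+4C\sqrt\eta\big).$$

Recall that $p_j\ge1$, and that $\|\mathbf b\|\le2m$ by Lemma 2. By (7), the total exact demand for good $j$ is

$$\sum_i\frac{s_{ij}^*\,(\mathbf p\cdot\mathbf w_i)}{p_j}\le\Big(C+\frac12\Big)\Big(1+\frac1C\Big)\Big(X_j+8mC\sqrt\eta\Big).$$

Here $X_j\le1$ and $8mC\sqrt\eta\le0.08/C$. Since $C\ge9$, the right side is at most $C+2$. This proves Theorem 4. □

## 6 Solving Fisher Markets with Reserve Prices

We prove Lemma 1 using the following standard consequence of the ellipsoid method. It is weak optimization from weak membership [GLS88, Section 4.3], applied to an epigraph.

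> Let $Q$ be a full-dimensional rational polytope given by inequalities. Let $f:Q\to[-M,M]$ be continuous and convex, with an oracle that evaluates it to any requested precision. Then a rational point of $Q$ whose value is within $\delta$ of the minimum can be found in time polynomial in the encoding lengths of $Q$, $M$ and $\delta$.

*Proof of Lemma 1.* Restrict each bundle of trader $i$ to the coordinates in $S_i$, which loses nothing. For $\mathbf p\ge\mathbf r$, let

$$G_i(\mathbf y,\mathbf p)=b_i\ln u_i(\mathbf y)-\mathbf p\cdot\mathbf y\qquad\text{and}\qquad\phi_i(\mathbf p)=\max_{\mathbf y\ge\mathbf 0}G_i(\mathbf y,\mathbf p).$$

The maximum is attained because $\mathbf p>\mathbf 0$ and $u_i$ grows at most linearly. If $u_i(\mathbf y)>0$ and $s=\mathbf p\cdot\mathbf y/b_i>1$, then by (1),

$$G_i(\mathbf y/s,\mathbf p)-G_i(\mathbf y,\mathbf p)\ge b_i(s-1-\ln s)>0.\tag{13}$$

So every maximizer costs at most $b_i$, and hence has all coordinates at most $b_i$.

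Let $\Pi(\mathbf x)$ be the objective of (5). The Lagrangian dual of (5) minimizes the convex function

$$D(\mathbf p)=\sum_i\phi_i(\mathbf p)+\|\mathbf p-\mathbf r\|$$

over $\mathbf p\ge\mathbf r$. For feasible $\mathbf x$ and $\mathbf p$,

$$D(\mathbf p)-\Pi(\mathbf x)=\sum_i\big(\phi_i(\mathbf p)-G_i(\mathbf x_i,\mathbf p)\big)+(\mathbf p-\mathbf r)\cdot(\mathbf 1-\mathbf X),\tag{14}$$

and every term on the right is nonnegative.

Slater's condition holds, so some pair $(\mathbf p^*,\mathbf x^*)$ makes (14) zero. For this pair, (13) gives

$$\|\mathbf p^*-\mathbf r\|=(\mathbf p^*-\mathbf r)\cdot\mathbf X^*\le\|\mathbf b\|.$$

We may therefore restrict the dual to the box $\mathbf r\le\mathbf p\le\mathbf r+\|\mathbf b\|\mathbf 1$.

We now solve both programs to any desired accuracy. Let $0<\gamma\le1/(2n)$ be a small rational. Note that $u_i(\mathbf y)\ge\gamma$ whenever all coordinates of $\mathbf y$ in $S_i$ are at least $\gamma$.

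*The primal.* Add the constraints $x_{ij}\ge\gamma$ for $j\in S_i$. The point with coordinates $(1-n\gamma)x_{ij}^*+\gamma$ shows that this costs at most $n\gamma(2\|\mathbf b\|+\|\mathbf r\|)$. On the resulting polytope $\gamma\le u_i\le1$, so the ellipsoid method applies to $-\Pi$.

*The dual.* To evaluate $\phi_i(\mathbf p)$, maximize $G_i$ over the box $[\gamma,b_i+1]^{S_i}$. Adding $\gamma$ to each coordinate of a maximizer shows that this costs at most $\gamma\|\mathbf p\|$. On this box $\gamma\le u_i\le b_i+1$, so the ellipsoid method applies. This gives an evaluation oracle for $D$. Moreover $-\|\mathbf p\|\le\phi_i(\mathbf p)\le b_i\ln(b_i+1)$, so the ellipsoid method applies to $D$ as well.

Taking $\gamma$ with polynomially many bits, we obtain in polynomial time a feasible pair with

$$D(\mathbf p)-\Pi(\mathbf x)\le\frac{\eta^2}{16}\min_ib_i.$$

By (14), this pair satisfies (S2), and $(\mathbf p-\mathbf r)\cdot(\mathbf 1-\mathbf X)\le\eta\|\mathbf b\|/2$.

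It remains to enforce the budgets. For each $i$ with $s_i=\mathbf p\cdot\mathbf x_i/b_i>1$, replace $\mathbf x_i$ by $\mathbf x_i/s_i$. Then (S1) holds, and (13) shows that (S2) is preserved.

Inequality (13) also shows that $s_i-1-\ln s_i\le\eta^2/16$, which forces $s_i\le1+\eta/2$. So the replacements increase $(\mathbf p-\mathbf r)\cdot(\mathbf 1-\mathbf X)$ by at most $\eta\|\mathbf b\|/2$, and (S3) holds. □

## 7 Conclusions

Equilibria of exchange markets are hard to approximate closely as soon as modest complementarity or satiation is allowed. We have shown that a coarser approximation is available in every concave market. Its factor is doubly logarithmic in the number of goods a trader wants. For CES and nested CES utilities, it is logarithmic in the inverse of the elasticity of substitution.

The main open question is whether one constant factor is achievable for all markets. This is open even for Leontief utilities. Our analysis depends on the size of the market only through Lemma 3, so a constant factor would follow from any bidding rule of comparable cost that keeps the average of $\ln K_i^t$ bounded. Since the logarithmic loss in online packing is unavoidable in general, we expect that such a result would need prices that can also fall.

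A second question concerns production. With joint production, a trader can lose utility because a by-product disappears, even though no price of an input has risen. Bids on prices do not protect against this. Is there a doubly logarithmic approximation for the full model of Arrow and Debreu?

## References

[AD54] K. Arrow and G. Debreu. Existence of an equilibrium for a competitive economy. *Econometrica*, 1954.

[BGH19] X. Bei, J. Garg and M. Hoefer. Ascending-price algorithms for unknown markets. *ACM Transactions on Algorithms*, 2019.

[BN09] N. Buchbinder and J. Naor. Online primal-dual algorithms for covering and packing. *Mathematics of Operations Research*, 2009.

[CCD20] Y. K. Cheung, R. Cole and N. Devanur. Tatonnement beyond gross substitutes? Gradient descent to the rescue. *Games and Economic Behavior*, 2020.

[CDDT09] X. Chen, D. Dai, Y. Du and S.-H. Teng. Settling the complexity of Arrow-Debreu equilibria in markets with additively separable utilities. *FOCS*, 2009.

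[CMPV05] B. Codenotti, B. McCune, S. Penumatcha and K. Varadarajan. Market equilibrium for CES exchange economies: existence, multiplicity, and computation. *FSTTCS*, 2005.

[CMV05] B. Codenotti, B. McCune and K. Varadarajan. Market equilibrium via the excess demand function. *STOC*, 2005.

[CPY17] X. Chen, D. Paparas and M. Yannakakis. The complexity of non-monotone markets. *Journal of the ACM*, 2017. arXiv:1211.4918.

[CSVY06] B. Codenotti, A. Saberi, K. Varadarajan and Y. Ye. Leontief economies encode nonzero sum two-player games. *SODA*, 2006.

[DFHM26] A. Deligkas, J. Fearnley, A. Hollender and T. Melissourgos. Fisher markets with approximately optimal bundles and the need for a PCP theorem for PPAD. arXiv:2604.27276, 2026.

[EG59] E. Eisenberg and D. Gale. Consensus of subjective probabilities: the pari-mutuel method. *Annals of Mathematical Statistics*, 1959.

[Eis61] E. Eisenberg. Aggregation of utility functions. *Management Science*, 1961.

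[GHV23] J. Garg, E. Husić and L. Végh. Auction algorithms for market equilibrium with weak gross substitute demands. arXiv:1908.07948; journal version, 2023.

[GK04] R. Garg and S. Kapoor. Auction algorithms for market equilibrium. *STOC*, 2004.

[GLS88] M. Grötschel, L. Lovász and A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.

[GN14] A. Gupta and V. Nagarajan. Approximating sparse covering integer programs online. *Mathematics of Operations Research*, 2014.

[GTV25] J. Garg, Y. Tao and L. Végh. Approximating competitive equilibrium by Nash welfare. *SODA*, 2025. arXiv:2402.09994.

[JMS03] K. Jain, M. Mahdian and A. Saberi. Approximating market equilibria. *APPROX*, 2003.

[NS18] Y. Nesterov and V. Shikhman. Computation of Fisher-Gale equilibrium by auction. *Journal of the Operations Research Society of China*, 2018.

[Ope26] OpenAI. The PCP-for-PPAD conjecture: a quasilinear reduction. Preprint, github.com/openai/math, September 2026.

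[Rub18] A. Rubinstein. Inapproximability of Nash equilibrium. *SIAM Journal on Computing*, 2018.
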